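\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm,hyperref}

\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\E{{\mathbb{E}}}
\def\K{{\mathcal{K}}}
\def\aff{{\mathsf{A}}}
\def\eps{{\epsilon}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{BB84 with Private Bases Tolerates\\ an Error Rate of 24.6\%}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much noise the BB84 quantum key distribution protocol can tolerate when its classical post-processing is unrestricted. Alice and Bob measure each of their qubits separately in a random one of two conjugate bases, and then talk over a public channel. An intercept-resend attack rules out a key at the error rate $25\%$. Chau obtained a key at every error rate below $20\%$, and this value was recently shown to be optimal for the standard protocol, in which the bases are announced.

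We prove that if the bases are kept private, then a positive key rate is achievable at every error rate up to $\frac{67}{272} \approx 24.63\%$. The quantum part of the protocol is unchanged. Against the rank-three attack that gives rise to the value $20\%$, we show that the threshold is exactly $25\%$. The proof passes to a Gaussian limit in which Alice and Bob select their data with weights that have very heavy tails. A Hardy-type uncertainty principle leaves the eavesdropper with no statistic of finite second moment under such weights, and a continuation argument connects them to weights that can be implemented. The case of arbitrary attacks with error rate between $24.63\%$ and $25\%$ remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

The BB84 protocol \cite{BB84} turns single-qubit measurements into a secret key, provided that the observed \textit{error rate} $Q$ is small enough. It is a long-standing problem to find the largest $Q$ for which some classical processing of the measurement records yields a key. Shor and Preskill reached $11\%$ with one-way communication \cite{ShorPreskill}, and Gottesman and Lo reached $18.9\%$ with two-way communication \cite{GottesmanLo}. The best published bounds that we know of date from the same period:
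\begin{enumerate}
\item If $Q < \frac15$, then a key can be distilled at a positive rate \cite{Chau}.
\item If $Q = \frac14$, then the data are compatible with an intercept-resend attack, and no key can be distilled \cite{GottesmanLo,Curty}.
\end{enumerate}
Bae and Ac\'in showed that repetition codes cannot improve the first bound \cite{BaeAcin}. Three recent preprints prove that $\frac15$ is optimal for the standard protocol under arbitrary two-way processing \cite{SunBhattiElkouss,ExactLimits,TightThresholds}.

The standard protocol, however, begins by announcing the bases. That announcement is itself a step of classical processing, and nothing obliges Alice and Bob to take it. We show that without it they can tolerate every $Q \leq \frac{67}{272}$. This covers more than nine tenths of the interval between the two bounds above. For error rates between $\frac{67}{272}$ and $\frac14$, we obtain a key against each attack outside a short interval in the one-parameter family of symmetric attacks. We do not settle the attacks in that interval.

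\subsection{Motivation}

The measured data must certify entanglement if they are to yield a key \cite{Curty}, and symmetric BB84 data do so for all $Q < \frac14$. So the problem asks how close this necessary condition is to being sufficient. The question of whether some form of data processing can pass $20\%$ and approach $25\%$ was raised again in \cite[Section IV]{Pirandola}. Quantum operations on several qubits are known to help \cite{SunGoodenough,TightThresholds}, but they take the protocol out of the prepare-and-measure class. Our result shows that nearly the whole range of error rates is available without them. It is a statement about feasibility: the proof gives no useful estimate of the key rate or the block length.

\subsection{Outline}

Subsection \ref{sec:model} defines the model. Section \ref{sec:results} states the results and relates them to earlier work. The next three sections prove the main technical result, Theorem \ref{thm:witness}. Section \ref{sec:gauss} derives an inequality that must hold in a Gaussian limit if our method of key distillation fails, section \ref{sec:kernel} bounds the growth of the eavesdropper's statistics, and section \ref{sec:heavy} combines the two to reach a contradiction. Section \ref{sec:conclusion} lists open problems. Two auxiliary proofs are in the appendices.

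\subsection{BB84 Model with Private Bases}
\label{sec:model}

We use the entanglement-based description of the protocol, and write $X,Y,Z$ for the Pauli matrices. In each of $N$ rounds, Alice and Bob receive one qubit each. Each party measures $Z$ or $X$ with probability $\frac12$, and records a \textit{letter} in $\Omega \triangleq \{0,1,+,-\}$. Thus, the letter $\omega$ has the effect $\frac12\proj{\omega}$, and it specifies both the basis and the outcome. In a \textit{collective attack}, the qubits are in a state $\rho^{\otimes N}$, and the eavesdropper, Eve, holds a purification. The error rate of $\rho$ is:
\begin{equation}
Q(\rho) \triangleq \tfrac12 - \tfrac14 \tr\big(\rho\,(X \otimes X + Z \otimes Z)\big) .
\end{equation}
A \textit{protocol} uses the letters, local randomness, and an authenticated public channel to produce keys $K_A$ and $K_B$. Its \textit{insecurity} is the probability that $K_A \neq K_B$, plus the trace distance between the actual state of $K_A$ and Eve (who also holds the transcript) and the state in which $K_A$ is replaced by an independent uniform string. We call $Q$ \textit{tolerable} if there are constants $R,\gamma,\delta > 0$ and, for every large $N$, a protocol with $\lfloor RN \rfloor$ key bits whose insecurity is at most $e^{-\gamma N}$ for all $\rho$ with $|Q(\rho) - Q| \leq \delta$.

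The Pauli matrices and the Hadamard matrix permute the four effects. Hence, by relabeling their letters, Alice and Bob can apply to both qubits of a round the same public random element of the group that these matrices generate. This replaces a state of error rate $Q$ by:
\begin{equation}
\label{eq:state}
\rho_{\eps,u} \triangleq \tfrac14\big(I + c\, X \otimes X + c\, Z \otimes Z - u\, Y \otimes Y\big), \qquad c \triangleq 1 - 2Q, \qquad \eps \triangleq 2c - 1 = 1 - 4Q ,
\end{equation}
for some $u$. Eve's system together with the public randomness is an extension of $\rho_{\eps,u}$, so giving her a purification of $\rho_{\eps,u}$ can only help her. We assume throughout that $0 < \eps < 1$. The eigenvalues of $4\rho_{\eps,u}$ are $1+2c+u$, $\mu_1$, $\mu_1$, and $\mu_2$, where:
\begin{equation}
\mu_1 \triangleq 1-u, \qquad \mu_2 \triangleq u - \eps .
\end{equation}
So Eve may choose any $u \in [\eps,1]$. The distribution of the letters does not depend on her choice.

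Let $\mathcal{C}_n$ be the cone of non-negative combinations of the projectors $\proj{\omega}$, $\omega \in \Omega^n$. Up to scaling, these are the effects of the events that one party can decide from $n$ letters and local randomness. For $A,B \in \mathcal{C}_n$ and $\rho = \rho_{\eps,u}$, Eve's unnormalized state and the weight of the joint event are:
\begin{equation}
\sigma(A,B) \triangleq \sqrt{\rho}^{\,\otimes n}(A \otimes B)\sqrt{\rho}^{\,\otimes n}, \qquad P(A,B) \triangleq \tr \sigma(A,B) .
\end{equation}
The \textit{affinity} of two positive trace-class operators is $\aff(\sigma,\sigma') \triangleq \tr\big(\sqrt{\sigma}\sqrt{\sigma'}\big)$. It is jointly concave \cite{Lieb} and continuous in trace norm \cite{PowersStormer}. A \textit{witness} for $\rho_{\eps,u}$ consists of an integer $n$ and operators $A_0,A_1,B_0,B_1 \in \mathcal{C}_n$ such that:
\begin{equation}
\label{eq:witness}
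\aff\big(\sigma(A_0,B_0),\sigma(A_1,B_1)\big)^2 > P(A_0,B_1)\,P(A_1,B_0) .
\end{equation}

\section{Main Results and Discussion}
\label{sec:results}

\subsection{Results on Tolerable Error Rates}

\begin{theorem}[Noise Tolerance of BB84 with Private Bases]
\label{thm:main}
Every error rate $Q \in \big(0,\frac{67}{272}\big]$ is tolerable.
\end{theorem}

Theorem \ref{thm:main} rests on two statements. The first reduces key distillation to finding a witness. The witness may depend on the unobserved parameter $u$.

\begin{proposition}[Key Distillation from Witnesses]
\label{prop:key}
If $\rho_{\eps,u}$ has a witness, then a key can be distilled from its letters at a positive rate. If $\rho_{\eps,u}$ has a witness for every $u \in [\eps,1]$, then $Q = \frac{1-\eps}{4}$ is tolerable.
\end{proposition}

Proposition \ref{prop:key} is proved in Appendix \ref{app:key} by known methods. The second statement is the main contribution of this paper.

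\begin{theorem}[Existence of Witnesses]
\label{thm:witness}
Let $0 < \eps < 1$ and $u \in [\eps,1]$. The state $\rho_{\eps,u}$ has a witness if:
\begin{equation}
\label{eq:condition}
\forall t \in (u,1), \quad (1-t)^2 (t-u)(u-\eps) < (1-u)(t+u)(t+\eps)^2 .
\end{equation}
\end{theorem}

Theorem \ref{thm:witness} is proved in section \ref{sec:heavy}. We first deduce Theorem \ref{thm:main} from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypothesis says that $\eps \geq \frac{1}{68}$. Fix $\eps \leq u < t < 1$, and put $a = t-u$ and $b = u-\eps$. The AM-GM inequality gives:
\begin{equation}
(t+u)(t+\eps)^2 = (a + 2b + 2\eps)(a + b + 2\eps)^2 \geq 3(4ab\eps)^{1/3} \cdot 9(2ab\eps)^{2/3} = 27 \cdot 16^{1/3}\, ab\eps .
\end{equation}
Since $27^3 \cdot 16 = 314928 > 314432 = 68^3$, the left side exceeds $ab$ when $b > 0$, and it trivially does so when $b = 0$. Together with $(1-t)^2 \leq 1-u$, this gives \eqref{eq:condition} for every $u \in [\eps,1]$. Theorem \ref{thm:witness} and Proposition \ref{prop:key} complete the proof.
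\end{proof}

For most attacks, condition \eqref{eq:condition} holds all the way to $Q = \frac14$.

\begin{corollary}[Key up to the Intercept-Resend Bound]
\label{cor:quarter}
Let $0 < Q < \frac14$ and $u \in [\eps,1]$. If $u = \eps$ or $u \geq \frac18$, then a key can be distilled from the letters of $\rho_{\eps,u}$ at a positive rate.
\end{corollary}

\begin{proof}
If $u = \eps$, then the left side of \eqref{eq:condition} vanishes. If $u \geq \frac18$, then $(t+u)(t+\eps)^2 > 2ut^2 \geq 8u^2(t-u) \geq (u-\eps)(t-u)$.
\end{proof}

The rank-three state $\rho_{\eps,\eps}$ is the attack that limits repetition codes to $Q < \frac15$ \cite{BaeAcin}. At $Q = \frac14$ it becomes the separable state $\frac14\sum_{\omega \in \Omega}\proj{\omega\omega}$. Hence the threshold against this attack is exactly $\frac14$.

\subsection{Further Discussion}

We begin with the idea of the proof. Alice and Bob keep only long blocks in which almost every letter is $0$. The small excess of $+$ over $-$ among Alice's other letters encodes a real number $x$, and Bob's letters encode a real number $y$ in the same way. In the limit, Eve holds a two-mode coherent state whose amplitudes are proportional to $x+y$ and $x-y$. Each party accepts its number with a weight such as $e^{-2tx^2}$, and encodes a bit in a small signed perturbation of that weight. To prevent a witness, Eve needs an observable that responds to the perturbation and has a small second moment.

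When $t < u$, an uncertainty principle shows that she has no non-zero statistic with a finite second moment. But the joint weight is integrable only for $t > 1$, and a plain truncation creates boundary terms that we cannot control. We therefore lower $t$ in small steps, and show that Eve's ability to prevent a witness survives each step. Condition \eqref{eq:condition} guarantees that the steps can be continued past $t = u$.

Several ingredients come from earlier work. Firstly, \eqref{eq:witness} is a quantum version of the criterion of Gohari, G\"unl\"u, and Kramer \cite{GGK}. It is turned into a protocol by Maurer's advantage distillation \cite{Maurer}, whose connection with the quantum Chernoff bound was developed in \cite{Stasiuk,Bhavsar}. The idea of not disclosing the basis appears in the SARG protocol \cite{SARG}, for a different purpose.

Secondly, the passage from many qubits to a bosonic mode is a form of local asymptotic normality \cite{GutaKahn}. The closest related results that we know of concern one-way quantum communication. Non-Gaussian inputs give positive quantum capacity to every single-mode Gaussian channel that is not antidegradable \cite{Mele,GaussianLand}, and \cite{GaussianLand} transfers this to qubit channels through a Gaussian limit. In our problem both parties select their data, and only real amplitudes are available, because $Y$ is never measured.

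Thirdly, Lemma \ref{lem:growth} below combines the Phragm\'en-Lindel\"of proof of Hardy's uncertainty principle \cite{Hardy} with the idea behind cross theorems for separately analytic functions \cite{Siciak}. Gaussian weights are also improved step by step in \cite{EKPV}, for Schr\"odinger evolutions. We prove the versions that we need.

Finally, our definition of tolerability asks for exponentially small insecurity against collective attacks. This is the hypothesis of the standard reduction from general attacks on qubit signals \cite{CKR,Nahar}. That reduction adds a public random permutation, a test of the error rate on disclosed rounds, and a further shortening of the key, and it loses only a polynomial factor and a constant power in the insecurity.

\section{Analysis of the Gaussian Limit}
\label{sec:gauss}

Fix $\eps$ and $u$. For $z \in \C^2$, define $\phi_z \in L^2(\R^2)$ by $\phi_z(s) \triangleq \pi^{-1/2}\exp\big(\sum_{j}\sqrt{\mu_j}\,z_j s_j - \frac12|s|^2\big)$, where $j$ ranges over $\{1,2\}$. Then:
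\begin{equation}
\label{eq:coherent}
\langle \phi_{\bar z},\phi_{z'}\rangle = \exp\Big(\tfrac14\sum_j \mu_j (z_j+z'_j)^2\Big), \qquad \|\phi_z\| = \exp\Big(\tfrac12\sum_j \mu_j (\re z_j)^2\Big) .
\end{equation}
For $x,y \in \R$, let:
\begin{equation}
\psi_{x,y} \triangleq e^{2uxy}\phi_{(x+y,\,x-y)}, \qquad P(x,y) \triangleq \|\psi_{x,y}\|^2 = \exp\big(2(1-c)(x^2+y^2) + 4cxy\big) .
\end{equation}
The last expression extends $P$ to $\C^2$, with $|P(x,y)| \leq e^{2|x|^2+2|y|^2}$. A \textit{weight} is a function $f \geq 0$ on $\R$ with $\int f(x)e^{2x^2}dx < \infty$. For weights, or differences of weights, we write:
\begin{equation}
\sigma(f,g) \triangleq \iint f(x)g(y)\proj{\psi_{x,y}}\,dx\,dy, \qquad P(f,g) \triangleq \tr\sigma(f,g) = P(g,f) .
\end{equation}
The next lemma shows that the letters can simulate this model.

\begin{lemma}[Gaussian Limit]
\label{lem:limit}
If $\rho_{\eps,u}$ has no witness, then $\aff\big(\sigma(f_0,f_0),\sigma(f_1,f_1)\big) \leq P(f_0,f_1)$ for all weights $f_0,f_1$.
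\end{lemma}

\begin{proof}
By trace norm continuity, it suffices to prove the inequality when $f_0$ and $f_1$ are non-negative measures supported on a finite set. For $x$ in this set, put $x_n = x\sqrt{(1+c)/n}$, $\ket{\chi_x} = \ket{0} + x_n\ket{1}$, and:
\begin{equation}
a_x \triangleq \proj{\chi_x} + n^{-1/4}\proj{1} = 2|x_n|\,\proj{\pm} + (1-|x_n|)\proj{0} + \big(x_n^2 + n^{-1/4} - |x_n|\big)\proj{1} ,
\end{equation}
where $\pm$ is the sign of $x$. For large $n$ the coefficients are non-negative. Therefore:
\begin{equation}
A_i = B_i \triangleq \sum_x f_i(x)\,e^{(1-c)x^2}a_x^{\otimes n} \in \mathcal{C}_n .
\end{equation}

Expand $a_x^{\otimes n} \otimes a_y^{\otimes n}$ according to the sets $S$ and $T$ of rounds in which the term $n^{-1/4}\proj{1}$ is chosen for Alice and for Bob. Each summand has rank one. Its contribution to $\sigma(a_x^{\otimes n},a_y^{\otimes n})$ can be written as $w_{S,T}\proj{\psi^{S,T}_{x,y}}$, where $w_{S,T} > 0$ is the trace of the contribution at $x = y = 0$, and $\psi^{S,T}_{x,y}$ is a product vector. The non-zero entries of $4\rho_{\eps,u}$ are $1+c$ at $(00,00)$ and $(11,11)$, $1-c$ at $(01,01)$ and $(10,10)$, $c+u$ between $00$ and $11$, and $c-u$ between $01$ and $10$. Hence, in the inner product $\langle\psi^{S,T}_{x,y},\psi^{S,T}_{x',y'}\rangle$, a round in $S \cup T$ contributes a factor $1+O(1/n)$, and any other round contributes $1 + g/n + O(1/n^2)$, where:
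\begin{equation}
g = (c+u)(xy+x'y') + (1-c)(xx'+yy') + (c-u)(xy'+x'y) .
\end{equation}
These inner products are thus uniformly bounded, and they tend to $e^g$ when $n \to \infty$ and $|S \cup T|/n \to 0$. On the other hand, since $\mu_1+\mu_2 = 2(1-c)$ and $\mu_1-\mu_2 = 2(c-u)$, equation \eqref{eq:coherent} gives:
\begin{equation}
\langle\psi_{x,y},\psi_{x',y'}\rangle = \exp\big(g + \tfrac12(1-c)(x^2+y^2+x'^2+y'^2)\big) .
\end{equation}

Let $w = \sum_{S,T} w_{S,T}$. Under the probability distribution $w_{S,T}/w$, the rounds are independent, and each lies in $S \cup T$ with probability $O(n^{-1/4})$. It follows that $P(A_0,B_1)/w$ and $P(A_1,B_0)/w$ both tend to $P(f_0,f_1)$. The affinity of two fixed non-negative combinations of the operators $\proj{\psi}$, for $\psi$ in a finite list of vectors, is a continuous function of the Gram matrix of the list. So joint concavity gives:
\begin{equation}
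\liminf_{n \to \infty} \frac{1}{w}\,\aff\big(\sigma(A_0,B_0),\sigma(A_1,B_1)\big) \geq \aff\big(\sigma(f_0,f_0),\sigma(f_1,f_1)\big) .
\end{equation}
The lemma follows because \eqref{eq:witness} fails for every $n$.
\end{proof}

We next take $f_0$ and $f_1$ close to each other. The supremum that appears is the quantum Fisher information of \cite{BraunsteinCaves}.

\begin{proposition}[Fisher Information Inequality]
\label{prop:fisher}
Suppose $\rho_{\eps,u}$ has no witness. Let $f$ be a weight, and let $h$ be a real function with $|h| \leq Cf$ for some constant $C$. Put $\sigma = \sigma(f,f)$ and $D = \sigma(h,f)+\sigma(f,h)$. Then:
\begin{equation}
\label{eq:fisher}
\sup_{L}\,\big\{2\tr(LD) - \tr(L^2\sigma)\big\} \geq 2P(h,h) ,
\end{equation}
where $L$ ranges over bounded self-adjoint operators.
\end{proposition}

\begin{proof}
Denote the supremum by $F$. For $0 < \lambda < 1/C$, let $f_\pm = f \pm \lambda h$ and $\sigma_\pm = \sigma(f_\pm,f_\pm)$. We have $\tr\sigma_+ + \tr\sigma_- = 2P(f,f) + 2\lambda^2P(h,h)$ and $P(f_+,f_-) = P(f,f) - \lambda^2P(h,h)$. So Lemma \ref{lem:limit} gives:
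\begin{equation}
\label{eq:hellinger}
\big\|\sqrt{\sigma_+} - \sqrt{\sigma_-}\big\|_2^2 = \tr\sigma_+ + \tr\sigma_- - 2\aff(\sigma_+,\sigma_-) \geq 4\lambda^2P(h,h) .
\end{equation}
Choose orthonormal eigenbases $(e_i)$ of $\sigma_+$ and $(e'_j)$ of $\sigma_-$, with eigenvalues $\alpha_i$ and $\alpha'_j$. Since $\sigma_+-\sigma_- = 2\lambda D$, and terms with $\alpha_i = \alpha'_j = 0$ can be omitted:
\begin{align}
\big\|\sqrt{\sigma_+} - \sqrt{\sigma_-}\big\|_2^2 & = \sum_{i,j}\frac{|\langle e_i,2\lambda De'_j\rangle|^2}{\big(\sqrt{\alpha_i}+\sqrt{\smash[b]{\alpha'_j}}\big)^2} \leq \sum_{i,j}\frac{|\langle e_i,2\lambda De'_j\rangle|^2}{\alpha_i+\alpha'_j} \nonumber \\
& = \sup_{M}\,\big\{4\lambda\re\tr(M^*D) - \tr(\sigma_+MM^*) - \tr(\sigma_-M^*M)\big\} ,
\end{align}
where $M$ ranges over operators of finite rank. Write $M = L + iL'$ with $L$ and $L'$ self-adjoint. Since $\sigma_\pm \geq \vartheta\sigma$ for $\vartheta = (1-C\lambda)^2$, the expression in braces is at most $4\lambda\tr(LD) - 2\vartheta\tr(L^2\sigma) \leq 2\lambda^2F/\vartheta$. Comparing with \eqref{eq:hellinger} and letting $\lambda \to 0$ proves \eqref{eq:fisher}.
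\end{proof}

\section{Analysis of the Growth of Eve's Statistics}
\label{sec:kernel}

We will take limits of the observables in \eqref{eq:fisher}, and these limits need not be bounded operators. So we work with kernels. Let $\K$ be the set of entire functions $k$ on $\C^2 \times \C^2$ that satisfy $|k(z,z')| \leq Ce^{C(|z|^2+|z'|^2)}$ for some $C$ depending on $k$. For $v \in \R^2$, define:
\begin{equation}
\label{eq:N}
N_k(v) \triangleq \sup_{z \in \C^2}\frac{\max\{|k(z,v)|,|k(v,z)|\}}{\|\phi_z\|} \in [0,\infty] .
\end{equation}
A bounded self-adjoint operator $L$ has the kernel $k(z,z') = \langle\phi_{\bar z},L\phi_{z'}\rangle \in \K$, and for this kernel $N_k(v) \leq \|L\phi_v\|$. The following lemma converts a second moment bound at real points into a pointwise bound at complex points.

\begin{lemma}[Growth of Kernels]
\label{lem:growth}
Fix $r_1,r_2 \in \R$, and suppose $k \in \K$ satisfies $I(k) \triangleq \int_{\R^2}N_k(v)^2e^{-r_1v_1^2-r_2v_2^2}dv < \infty$.
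\begin{enumerate}
\item If $r_j > 0$ and $b_j > \sqrt{\mu_jr_j}$ for $j = 1,2$, then for a constant $C$ that does not depend on $k$:
\begin{equation}
\label{eq:growth}
|k(z,z')| \leq C\,I(k)^{1/2}\exp\Big(\tfrac12\sum_j b_j\big(|z_j|^2+|z'_j|^2\big)\Big) .
\end{equation}
\item If $r_1 < 0$, then $k = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that, for all real $r_j$ and all positive $\tau_j \neq 1$, inequality \eqref{eq:growth} holds whenever:
\begin{equation}
b_j > b_j^0 \triangleq \tfrac12\big(\mu_j\tau_j + r_j/\tau_j\big) .
\end{equation}
Part 1 then follows by optimizing $\tau_j$. If $r_1 < 0$, then a small $\tau_1$ permits $b_1 < 0$, and Liouville's theorem in the variable $z_1$ gives part 2.

Choose $\theta_j$ with $\cos 2\theta_j = \tau_j$, taking $\theta_j \in (0,\frac{\pi}{4})$ if $\tau_j < 1$, and $\theta_j$ purely imaginary if $\tau_j > 1$. For $z \in \C^2$, define the curve $\gamma_z:\C \to \C^2$ with coordinates:
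\begin{equation}
\gamma_{z,j}(\zeta) \triangleq (\re z_j)\frac{\cos\theta_j\zeta}{\cos\theta_j} + i(\im z_j)\frac{\sin\theta_j\zeta}{\sin\theta_j} .
\end{equation}
It satisfies $\gamma_z(1) = z$, $\gamma_z(-\bar\zeta) = \overline{\gamma_z(\zeta)}$, and $\gamma_{z,j}(\zeta+2)+\gamma_{z,j}(\zeta-2) = 2\tau_j\gamma_{z,j}(\zeta)$. Consequently, for real $s$:
\begin{equation}
\label{eq:boundary}
\gamma_{z,j}(is) = (\re z_j)\frac{\cosh\theta_js}{\cos\theta_j} - (\im z_j)\frac{\sinh\theta_js}{\sin\theta_j} \in \R, \qquad \re\gamma_{z,j}(2+is) = \tau_j\gamma_{z,j}(is) .
\end{equation}
Let $S$ be a random variable with the even density $1/(2\cosh(\pi s/2))$. Then $\E[e^{aS}] = 1/\cos a$ for $|\re a| < \frac{\pi}{2}$. Using $2\cos^2\theta_j = 1+\tau_j$ and $2\sin^2\theta_j = 1-\tau_j$, we get:
\begin{equation}
\label{eq:second}
\E\big[\gamma_{z,j}(iS)^2\big] = (\re z_j)^2\,\frac{1/\tau_j+1}{1+\tau_j} + (\im z_j)^2\,\frac{1/\tau_j-1}{1-\tau_j} = \frac{|z_j|^2}{\tau_j} .
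\end{equation}

Consider the entire function $g(\zeta) = k(\gamma_z(\zeta),\gamma_{z'}(2-\zeta))$. On the strip $0 \leq \re\zeta \leq 2$, it satisfies $\log|g(\zeta)| \leq Ce^{\kappa|\im\zeta|}$ with $\kappa = 2\max_j\re\theta_j < \frac{\pi}{2}$. Under this growth condition, the Poisson inequality for the strip \cite[Chapter V, Lemma 4.2]{SteinWeiss} states that:
\begin{equation}
\log|g(1)| \leq \tfrac12\E\big[\log|g(iS)|\big] + \tfrac12\E\big[\log|g(2+iS)|\big] .
\end{equation}
By \eqref{eq:coherent}, \eqref{eq:N}, and \eqref{eq:boundary}:
\begin{align}
|g(is)| & \leq N_k(\gamma_z(is))\exp\Big(\tfrac12\sum_j\mu_j\tau_j^2\,\gamma_{z',j}(-is)^2\Big) , \\
|g(2+is)| & \leq N_k(\gamma_{z'}(-is))\exp\Big(\tfrac12\sum_j\mu_j\tau_j^2\,\gamma_{z,j}(is)^2\Big) .
\end{align}
Let $J(v) = N_k(v)^2e^{-r_1v_1^2-r_2v_2^2}$ and $V(z) = \E[J(\gamma_z(iS))]$. Combining the last three displays with \eqref{eq:second} and Jensen's inequality, we obtain, whenever $V(z)$ and $V(z')$ are finite:
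\begin{equation}
\label{eq:pointwise}
|k(z,z')|^4 \leq V(z)V(z')\exp\Big(2\sum_jb_j^0\big(|z_j|^2+|z'_j|^2\big)\Big) .
\end{equation}

By \eqref{eq:boundary}, the map $z_j \mapsto \gamma_{z,j}(is)$ is a real linear functional on $\C$ whose norm is bounded away from zero uniformly in $s$. So it sends Lebesgue measure on any unit disc to a measure with uniformly bounded density. Hence the integral of $V$ over any unit polydisc is at most $C\,I(k)$. Now $|k(z,z')|^4$ is at most its average over the unit polydisc centered at $(z,z')$. On that polydisc, the exponential in \eqref{eq:pointwise} is at most a constant times $\exp\big(2\sum_jb_j(|z_j|^2+|z'_j|^2)\big)$ evaluated at the center, because $b_j > b_j^0$. This proves \eqref{eq:growth}.
\end{proof}

\section{Analysis of Heavy-Tailed Weights}
\label{sec:heavy}

We now extend \eqref{eq:fisher} to weights $f(y) = q(y)e^{-2ty^2}$ with small $t$. The perturbation $h$ is replaced by integration against $p(x)e^{2\xi x^2}$ along the imaginary axis. Throughout this section, $p$ denotes an even real polynomial, and $q$ denotes a real polynomial with $q \geq 1$ on $\R$. We write $\|\cdot\|$ for the Euclidean norm of $(x,y) \in \C^2$.

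For $t > 0$ and $\xi > \eps$, define the quadratic form $W_{t,\xi}(x,y) \triangleq -2\xi x^2 + 2ty^2 - 4uxy$, and for a polynomial $g$, let:
\begin{equation}
\label{eq:Lambda}
\Lambda_{t,\xi}(g) \triangleq \iint_{\R^2}g(iw,y)\,e^{-W_{t,\xi}(iw,y)}\,dw\,dy .
\end{equation}
For an entire function $g$, we define $\Lambda_{t,\xi}(g)$ as the limit of its values on the Taylor polynomials of $g$, when this limit exists. We will use the following consequence of Cauchy's estimate. If $|g| \leq Ce^{B}$ for a positive Hermitian form $B$, then the homogeneous part of $g$ of degree $m$ satisfies:
\begin{equation}
\label{eq:cauchy}
|g_m| \leq C\varrho^{-m}e^{\varrho^2B} \quad \text{for every } \varrho > 1 .
\end{equation}

For $k \in \K$, let $\ell_k(x,y) \triangleq k(z,z) + k(z^\flat,z^\flat)$, where $z = (x+y,x-y)$ and $z^\flat = (x+y,y-x)$. Define:
\begin{align}
E_{t,q}(k) & \triangleq \iint_{\R^2}q(x)q(y)\,e^{-2t(x^2+y^2)+4uxy}\,N_k(x+y,x-y)^2\,dx\,dy , \\
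G_\xi(p) & \triangleq \iint_{\R^2}p(iw)p(iw')\,e^{-2\xi(w^2+w'^2)}P(iw,iw')\,dw\,dw' .
\end{align}
The second integral converges, and $G_\xi(1) > 0$, because $0 < P(iw,iw') \leq e^{2\eps(w^2+w'^2)}$. A change of variables shows that $E_{t,q}(k) \geq \frac12I(k)$, where $I(k)$ is the integral in Lemma \ref{lem:growth} with $r_1 = t-u$ and $r_2 = t+u$. We call the pair $(t,\xi)$ \textit{exposed} if, for all $p$ and $q$:
\begin{equation}
\label{eq:exposed}
\sup_k\,\Big\{2\re\Lambda_{t,\xi}\big(p(x)q(y)\ell_k(x,y)\big) - E_{t,q}(k)\Big\} \geq 2G_\xi(p) ,
\end{equation}
where the supremum is over those $k \in \K$ for which $E_{t,q}(k)$ is finite and the first term is defined. This is the extended form of \eqref{eq:fisher}.

For $t \geq u$, put:
\begin{equation}
\beta_1(t) \triangleq \sqrt{(1-u)(t-u)}, \qquad \beta_2(t) \triangleq \sqrt{(u-\eps)(t+u)} ,
\end{equation}
and for $b_1,b_2 > 0$, put $B_b(x,y) \triangleq b_1|x+y|^2 + b_2|x-y|^2$. If $t > u$ and $b_j > \beta_j(t)$, then part 1 of Lemma \ref{lem:growth} gives:
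\begin{equation}
\label{eq:ell}
|\ell_k| \leq C\,E_{t,q}(k)^{1/2}\,e^{B_b} \quad \text{on } \C^2 ,
\end{equation}
with $C$ independent of $k$ and $q$.

\begin{lemma}[Initial Step]
\label{lem:start}
If $\rho_{\eps,u}$ has no witness, then $(25,25)$ is exposed.
\end{lemma}

\begin{proof}
Fix $p$ and $q$, and let $f(y) = q(y)e^{-50y^2}$, which is a weight. Let $\mathcal{F}$ be the space of entire functions of one variable with finite norm $\sup_{x \in \C}|g(x)|e^{-22|x|^2}$. Since $\beta_j(25) < 10$, inequality \eqref{eq:ell} holds with $B_b = 20\|\cdot\|^2$. Hence:
\begin{equation}
g_k(x) \triangleq \int_\R f(y)e^{4uxy}\ell_k(x,y)\,dy \quad \text{satisfies} \quad \|g_k\|_{\mathcal{F}} \leq C\,E_{25,q}(k)^{1/2} .
\end{equation}
Let $H(g) = \int_\R p(iw)e^{-50w^2}g(iw)\,dw$. By \eqref{eq:cauchy} and dominated convergence, $H(g_k) = \Lambda_{25,25}(pq\ell_k)$.

We approximate $H$ by real functions. By \eqref{eq:cauchy}, the functionals $g \mapsto \sum_{m \leq n}H(x^m)g^{(m)}(0)/m!$ converge to $H$ in the dual norm of $\mathcal{F}$. Their coefficients are real, because $p$ is even and real. Each of them is in turn a dual norm limit of its mollifications on the real line, because all derivatives are locally uniformly bounded on the unit ball of $\mathcal{F}$. So there are real, smooth, compactly supported functions $h_n$ such that integration against $h_n$ converges to $H$ in the dual norm. Applying this in each variable of $P(x,y)$ gives $P(h_n,h_n) \to G_{25}(p)$.

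Each $|h_n|$ is bounded by a multiple of $f$. By Proposition \ref{prop:fisher}, there is an operator $L_n$ that achieves the bound in \eqref{eq:fisher} up to $1/n$. Its kernel $k_n$ satisfies $E_{25,q}(k_n) \leq \tr(L_n^2\sigma)$ and $\int h_ng_{k_n} = \tr(L_nD)$. Therefore:
\begin{equation}
2\int_\R h_ng_{k_n} - E_{25,q}(k_n) \geq 2P(h_n,h_n) - \frac1n .
\end{equation}
The first term is $O\big(E_{25,q}(k_n)^{1/2}\big)$, so $E_{25,q}(k_n)$ is bounded. Then $\int h_ng_{k_n} - H(g_{k_n}) \to 0$, and \eqref{eq:exposed} follows.
\end{proof}

To lower $t$, we need $\Lambda_{t,\xi}$ to be continuous on functions that grow as in \eqref{eq:ell}. The plane of integration in \eqref{eq:Lambda} is not the best one for this purpose, and the following definition describes when a good plane exists. We call $(t,\xi)$ \textit{admissible} if $t \geq u$, $\xi > \eps$, and:
\begin{equation}
\label{eq:admissible}
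\xi t + u^2 - \beta_1\beta_2 > \Big|\tfrac12(t-\xi)(\beta_1+\beta_2) + u(\beta_1-\beta_2)\Big| , \quad \text{where } \beta_j = \beta_j(t) .
\end{equation}

\begin{lemma}[Existence of Admissible Pairs]
\label{lem:admissible}
The pair $(25,25)$ is admissible. If \eqref{eq:condition} holds, then for every $t \geq u$, the set of $\xi$ for which $(t,\xi)$ is admissible is a non-empty open interval.
\end{lemma}

Lemma \ref{lem:admissible} is an elementary calculation, given in Appendix \ref{app:admissible}. It is the only place where \eqref{eq:condition} is used.

\begin{lemma}[Change of Plane]
\label{lem:plane}
Let $(t_*,\xi_*)$ be admissible. There exist $b_j > \beta_j(t_*)$, a number $\eta$ with $0 < 3\eta < \min\{t_*,\xi_*-\eps\}$, and a real two-dimensional subspace $\Pi \subset \C^2$ with a Lebesgue measure, such that:
\begin{enumerate}
\item On $\Pi$, the form $W_{t_*,\xi_*}$ is real and at least $B_b + 10\eta\|\cdot\|^2$.
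\item If $|t-t_*| < \eta$, $|\xi-\xi_*| < \eta$, and $g$ is entire with $|g| \leq C\exp(B_b+\eta\|\cdot\|^2)$, then $\Lambda_{t,\xi}(g) = \int_\Pi g\,e^{-W_{t,\xi}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W = W_{t_*,\xi_*}$. Choose $b_j > \beta_j(t_*)$ such that \eqref{eq:admissible} still holds with $b_j$ in place of $\beta_j$. Regarding $W$ and $B_b$ as real symmetric matrices, we compute:
\begin{equation}
\det(W \mp B_b) = -4\Big(\xi_*t_* + u^2 - b_1b_2 \pm \big(\tfrac12(t_*-\xi_*)(b_1+b_2) + u(b_1-b_2)\big)\Big) < 0 .
\end{equation}
Since $B_b$ is positive definite, the roots of $\lambda \mapsto \det(W-\lambda B_b)$ satisfy $\lambda_1 > 1$ and $\lambda_2 < -1$. Let $e_1,e_2 \in \R^2$ be the corresponding $B_b$-orthonormal eigenvectors, and let $\Pi = \{s_1e_1+is_2e_2 : s \in \R^2\}$. On $\Pi$, we have $W = \lambda_1s_1^2 + |\lambda_2|s_2^2$ and $B_b = s_1^2+s_2^2$. This gives part 1 for small $\eta$.

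Normalize the measure on $\Pi$ so that $\int_\Pi e^{-W}$ equals $\Lambda_{t_*,\xi_*}(1) = \pi/\big(2\sqrt{\xi_*t_*+u^2}\big)$. Both $\Pi$ and $i\R \times \R$ span $\C^2$ over $\C$. So, by integration by parts, both $\Lambda_{t_*,\xi_*}$ and $g \mapsto \int_\Pi ge^{-W}$ vanish on $\partial g - g\,\partial W$ for every polynomial $g$ and $\partial \in \{\partial_x,\partial_y\}$. Since $W$ is non-degenerate, induction on the degree shows that the two functionals agree on all polynomials.

Next, $|W-W_{t,\xi}| \leq 2\eta\|\cdot\|^2$, while $\re W \geq 6\eta\|\cdot\|^2$ on both planes. Expanding $e^{W-W_{t,\xi}}$ in its power series and using dominated convergence proves part 2 for polynomials. The general case follows from \eqref{eq:cauchy} with $\varrho$ close to $1$.
\end{proof}

\begin{lemma}[Continuation Step]
\label{lem:step}
Every admissible pair $(t_*,\xi_*)$ has a neighborhood $U \subset \R^2$ with the following property. If $(t,\xi),(t',\xi') \in U$, $t > u$, $t' \leq t$, and $(t,\xi)$ is exposed, then $(t',\xi')$ is exposed.
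\end{lemma}

\begin{proof}
Take $b$, $\eta$, and $\Pi$ from Lemma \ref{lem:plane}. Let $U$ be a neighborhood on which $|t-t_*| < \eta$, $|\xi-\xi_*| < \eta$, and $\beta_j(t) < b_j$ whenever $t \geq u$. Fix $p$ and $q$. Let $T_n$ be the Taylor polynomial of degree $n$ of the exponential function, and put:
\begin{equation}
p_n(x) = p(x)\,T_n\big(2(\xi'-\xi)x^2\big), \qquad q_n(y) = q(y)\,T_n\big(2(t-t')y^2\big) .
\end{equation}
Then $p_n$ is even and real, and $q_n \geq 1$ on $\R$ because $t' \leq t$. Since $|\xi'-\xi| < 2\eta < \xi-\eps$, dominated convergence gives $G_\xi(p_n) \to G_{\xi'}(p)$. Moreover, $p_nq_ne^{-W_{t,\xi}} \to pq\,e^{-W_{t',\xi'}}$ pointwise, and part 1 of Lemma \ref{lem:plane} gives:
\begin{equation}
\label{eq:dominate}
\big|p_nq_ne^{-W_{t,\xi}}\big|\,e^{B_b} \leq |pq|\,e^{-4\eta\|\cdot\|^2} \quad \text{on } \Pi .
\end{equation}

Since $(t,\xi)$ is exposed, there are kernels $k_n \in \K$ with:
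\begin{equation}
\label{eq:near}
2\re\int_\Pi p_nq_n\ell_{k_n}e^{-W_{t,\xi}} - E_{t,q_n}(k_n) \geq 2G_\xi(p_n) - \frac1n ,
\end{equation}
where we used \eqref{eq:ell} and part 2 of Lemma \ref{lem:plane} to write $\Lambda_{t,\xi}$ as an integral. By \eqref{eq:ell} and \eqref{eq:dominate}, this integral is $O\big(E_{t,q_n}(k_n)^{1/2}\big)$ uniformly in $n$. Hence $E_{t,q_n}(k_n)$ is bounded, and the kernels $k_n$ satisfy a common bound of the form \eqref{eq:growth}. By Montel's theorem, a subsequence converges locally uniformly to some $k \in \K$ that satisfies the same bound.

Along this subsequence, \eqref{eq:dominate} shows that the integral in \eqref{eq:near} tends to $\int_\Pi pq\ell_ke^{-W_{t',\xi'}}$, which equals $\Lambda_{t',\xi'}(pq\ell_k)$ by Lemma \ref{lem:plane}. Furthermore, \eqref{eq:N} implies $N_k \leq \liminf_n N_{k_n}$ pointwise, and $q_n(y)e^{-2ty^2} \to q(y)e^{-2t'y^2}$. So Fatou's lemma gives $E_{t',q}(k) \leq \liminf_nE_{t,q_n}(k_n)$. Passing to the limit in \eqref{eq:near} proves \eqref{eq:exposed} for $(t',\xi')$.
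\end{proof}

Note that Lemma \ref{lem:step} does not require $t' > u$. This is what lets us pass the critical value.

\begin{proof}[Proof of Theorem \ref{thm:witness}]
Suppose that \eqref{eq:condition} holds and $\rho_{\eps,u}$ has no witness. Let $\mathcal{T}$ be the set of $t > u$ for which some admissible pair $(t,\xi)$ is exposed. For fixed $t$, the admissible $\xi$ form an interval by Lemma \ref{lem:admissible}. Lemma \ref{lem:step} with $t' = t$ shows that being exposed is a locally constant property on this interval. Hence, for $t \in \mathcal{T}$, every admissible pair $(t,\xi)$ is exposed.

By Lemmas \ref{lem:start} and \ref{lem:admissible}, $25 \in \mathcal{T}$. Let $t_* = \inf\mathcal{T} \geq u$, and use Lemma \ref{lem:admissible} to choose an admissible pair $(t_*,\xi_*)$. By continuity, $(t,\xi_*)$ is admissible for all $t \geq u$ close to $t_*$. Taking such a $t$ in $\mathcal{T}$ and applying Lemma \ref{lem:step}, we find that $(t',\xi_*)$ is exposed for all $t'$ slightly smaller than $t_*$. If $t_* > u$, this contradicts the definition of $t_*$.

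Therefore $t_* = u$, and $(t',\xi_*)$ is exposed for some $t' \in (0,u)$. For this $t'$ we have $r_1 = t'-u < 0$. By part 2 of Lemma \ref{lem:growth}, the only $k \in \K$ with $E_{t',1}(k) < \infty$ is $k = 0$. So \eqref{eq:exposed} with $p = q = 1$ reads $0 \geq 2G_{\xi_*}(1)$, which is false. Thus $\rho_{\eps,u}$ has a witness.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We showed that the BB84 measurements, followed only by classical processing, yield a secret key at every error rate up to $\frac{67}{272}$ when the bases are kept private. No protocol can tolerate the error rate $\frac14$, so the threshold is now located to within $\frac{1}{272}$. Against the rank-three attack it equals $\frac14$. The following problems remain open:
\begin{enumerate}
\item Is every $Q \in \big(\frac{67}{272},\frac14\big)$ tolerable? By Proposition \ref{prop:key} and the proof of Corollary \ref{cor:quarter}, only the attacks with $\eps < u < \frac18$ need to be considered. Condition \eqref{eq:condition} fails for some of them when $\eps$ is small, for example at $u = \frac{1}{32}$ and $t = \frac{1}{16}$ as $\eps \to 0$. So a sharper analysis of that condition cannot close the gap.
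\item Our proof of Theorem \ref{thm:witness} is by contradiction and compactness. It would be useful to have explicit witnesses, and bounds on the block length and key rate.
\item Can private bases increase the key rate at the small error rates that occur in practice?
\end{enumerate}

\appendices

\section{Proof of Proposition \ref{prop:key}}
\label{app:key}

\begin{proof}
\textbf{Part 1:} Suppose $\rho_{\eps,u}$ has a witness, and write $P_{ij} = P(A_i,B_j)$. By \eqref{eq:witness}, $P_{00}$ and $P_{11}$ are positive. Let $\hat\sigma_i = \sigma(A_i,B_i)/P_{ii}$. Then:
\begin{equation}
r \triangleq \frac{P_{01}P_{10}}{P_{00}P_{11}} < a \triangleq \aff(\hat\sigma_0,\hat\sigma_1)^2 \leq 1 .
\end{equation}
On a block of $2nm$ rounds, Alice outputs the bit $K = i$ with an effect proportional to $(A_i \otimes A_{1-i})^{\otimes m}$, and otherwise rejects. The constant of proportionality is the same for both values of $i$, and is small enough for this to be a randomized function of her letters. Bob produces a bit $K'$ from $B_0$ and $B_1$ in the same way. They announce only whether they rejected.

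Condition on the event that both accept, which has positive probability. Then $K \neq K'$ with probability at most $r^m$, so $H(K|K') = O(mr^m)$. Given also that $K = K'$, the bit $K$ is uniform, and Eve holds $\omega_K^{\otimes m}$, where $\omega_i = \hat\sigma_i \otimes \hat\sigma_{1-i}$. For $s \in [0,1]$, the Cauchy-Schwarz inequality gives:
\begin{equation}
\tr\big(\omega_0^s\omega_1^{1-s}\big) = \tr\big(\hat\sigma_0^s\hat\sigma_1^{1-s}\big)\tr\big(\hat\sigma_0^{1-s}\hat\sigma_1^s\big) \geq a .
\end{equation}
The quantum Chernoff lower bound \cite{NussbaumSzkola} states that the least error probability $p_m$ in distinguishing $\omega_0^{\otimes m}$ from $\omega_1^{\otimes m}$ is at least $e^{-o(m)}\big(\inf_s\tr\omega_0^s\omega_1^{1-s}\big)^m$. Conditional entropy is at least conditional min-entropy, which here equals $-\log_2(1-p_m) \geq p_m$. Since telling Eve whether $K = K'$ can only lower her uncertainty, we get $H(K|E) \geq (1-r^m)a^me^{-o(m)}$. We fix $m$ so large that $H(K|E) > H(K|K')$.

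Now set $K = K' = 0$ if either party rejects, and let $T$ denote the announcements. Without conditioning on acceptance, there are then constants with:
\begin{equation}
\label{eq:entropy}
H(K|K'T) < h_1 < h_2 < H(K|ET) .
\end{equation}
We apply one-way key distillation \cite{DevetakWinter} to $M$ independent blocks. Let $\Delta = (h_2-h_1)/4$. Alice sends a random hash of her string of length $\lceil(h_1+\Delta)M\rceil$. Bob recovers the string by minimum conditional entropy decoding, with error probability $e^{-\Omega(M)}$ \cite{CsiszarKorner}. By the quantum asymptotic equipartition property \cite{TCR}, the string has smooth min-entropy at least $(h_2-\Delta)M$ given Eve's systems and the announcements, with smoothing parameter $e^{-\Omega(M)}$. Hence two-universal hashing to $\lfloor\Delta M\rfloor$ bits gives a key with insecurity $e^{-\Omega(M)}$ \cite{Renner}. These exponents depend only on $\Delta$ and the dimensions of one block. Correctness uses only the first inequality in \eqref{eq:entropy}, and secrecy uses only the last.

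\textbf{Part 2:} Suppose there is a witness for every $u \in [\eps,1]$, and construct the above protocol for each $u$. Run it on a state $\rho_{\eps',u'}$. Both entropies in \eqref{eq:entropy} are continuous in $(\eps',u')$, and the first does not depend on $u'$. So there are $\delta_u > 0$ and an open interval $J_u \ni u$ such that, whenever $|\eps'-\eps| \leq \delta_u$, the protocol is correct for all $u'$ and secret for all $u' \in J_u$.

Finitely many intervals $J_{u_1},\dots,J_{u_l}$ cover $[\eps,1]$, and they also cover $[\eps',1]$ when $\eps'$ is close to $\eps$. Alice and Bob apply the symmetrization leading to \eqref{eq:state}, divide the rounds into $l$ groups of equal size, and run the $j$th protocol on the $j$th group. They truncate the $l$ keys to a common length that is linear in $N$, and output the bitwise XOR. For every state with error rate close enough to $Q$, all $l$ keys are correct and at least one is secret, up to insecurity $e^{-\Omega(N)}$. The groups are independent, so the XOR is correct and secret as well. Hence $Q$ is tolerable.
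\end{proof}

\section{Proof of Lemma \ref{lem:admissible}}
\label{app:admissible}

\begin{proof}
At $t = \xi = 25$ we have $\beta_j \leq \sqrt{26}$, and \eqref{eq:admissible} is immediate. For fixed $t$, admissibility consists of three strict linear inequalities in $\xi$, so it defines an open interval. We show that this interval is non-empty.

Suppose first that $\beta_1 \leq \beta_2$. For $\xi = t$, inequality \eqref{eq:admissible} becomes:
\begin{equation}
t^2+u^2 > \beta_1\beta_2 + u(\beta_2-\beta_1) .
\end{equation}
The right side is affine in $\beta_1 \in [0,\beta_2]$, so it is at most $\max\{u\beta_2,\beta_2^2\}$. Both $u^2$ and $\beta_2^2$ are smaller than $t^2+u^2$, since $\beta_2^2 < u(t+u) \leq t^2+u^2$. So the inequality holds. It continues to hold for $\xi$ slightly larger than $t$, and such $\xi$ exceed $\eps$.

Suppose now that $\beta_1 > \beta_2$, which forces $t > u$. Choose $\xi = t + 2u(\beta_1-\beta_2)/(\beta_1+\beta_2) > \eps$. Then the right side of \eqref{eq:admissible} vanishes. After multiplication by $\beta_1+\beta_2$, the inequality becomes:
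\begin{equation}
(t+u)^2\beta_1 + (t-u)^2\beta_2 > \beta_1^2\beta_2 + \beta_1\beta_2^2 = (1-u)(t-u)\beta_2 + (u-\eps)(t+u)\beta_1 ,
\end{equation}
or equivalently:
\begin{equation}
(t+u)(t+\eps)\beta_1 > (t-u)(1-t)\beta_2 .
\end{equation}
This is clear for $t \geq 1$. For $u < t < 1$, squaring and dividing by $(t+u)(t-u)$ turns it into \eqref{eq:condition}.
\end{proof}

\end{document}
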